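\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\De}{\Delta}
\newcommand{\vphi}{\varphi}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\D}{{\rm d}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Im}{\operatorname{Im}}
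\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large\sf The $A_{N-1}$ Toda/$\SU(N)$ quiver relation\\ at arbitrary gauge coupling}

\vspace*{5mm}{\bf Abstract:}
\end{center}
\noindent The relation between the chiral blocks of the 2$d$ $A_{N-1}$ Toda theories and the instanton partition functions of conformal $\cN=2$ $\SU(N)$ quivers is an identity of power series around weak coupling. We prove that, for linear and necklace quivers of any rank and length, both sides converge and continue to holomorphic functions on the whole Teichm\"uller space. The central charge and the masses are arbitrary complex numbers. The Coulomb parameters only have to keep away from the zeros of the Kac determinant.

\section{Introduction}

In 2009 Wyllard \cite{W}, extending the work of Alday, Gaiotto and Tachikawa \cite{AGT}, proposed that the instanton partition functions \cite{Nek} of conformal $\SU(N)$ quivers are chiral blocks of the $A_{N-1}$ Toda theory with semi-degenerate insertions. The proposal has since been established to all orders in the instanton expansion \cite{AFLT,FL,SV,MO,Neg}.

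The exactly marginal couplings of these theories are the moduli of a punctured sphere or torus \cite{Gai}. The instanton expansion is tied to one cusp of this moduli space, whereas S-duality compares different cusps, some of them strongly coupled \cite{AS}. One would therefore like to know whether the two series define functions for all values of the couplings, and whether these functions have singularities away from the cusps.

For $N=2$ and $c>25$ the probabilistic construction of the Liouville theory gives convergent blocks \cite{GKRV} and a global theory of them \cite{BGKRX}. For higher rank the general results known to us concern the radius of convergence. The case $b^2=-1$ is treated in \cite{ITY,GIL,ABT}. Le~Floch obtained radius one for the $\cN=2^*$ theory when $b^2\notin[0,\infty)$ \cite{LF1}. He also obtained a positive, $b$-dependent radius for the theory with $2N$ fundamentals in the same range, and for general quivers when $b^2\notin\RR$ \cite{LF2}.

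In this paper we show that for every $N$ and every $b\neq0$ the two sides can be continued along any path in the space of couplings. The main step is a subexponential bound on the semi-degenerate vertex operator in the ordinary free-boson Fock norm. We obtain it from the gauge theory for $b^2<0$, and carry it to all other parameters by complex analysis. The continuation is then constructed by sewing along curves that are not circles. This way of sewing is due to Segal \cite{Seg}. It has been developed for unitary representations in \cite{GKRV,BGKRX,HT}, and a version of it underlies the pillow argument of \cite{MSZ}. Here we need it without unitarity.

Section \ref{weak} fixes the notation and states the known results that we use. Section \ref{any} contains the theorem and its proof, and section \ref{disc} lists what remains open. Two lemmas are proved in the appendix.

\section{Toda blocks \& $\SU(N)$ quivers at weak coupling}\label{weak}

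The partition functions are homogeneous of degree zero in the dimensionful parameters. We use this to set
\be
\ep_1=ib\,,\qquad \ep_2=i/b\,,\qquad \ep=\ep_1+\ep_2\,,\qquad \Im\ep_1\ge0\,.
\ee
Thus $\ep_1\ep_2=-1$, and $\ep_1$ is real exactly when $b^2<0$. The parameters of \cite{W} differ from ours by a factor of $i$. Throughout, $N\geq2$.

\subsection{The $A_{N-1}$ Toda chiral blocks}

Let $\FF$ be the Fock space of the oscillators
\be
[J^i_l,J^j_{l'}]=l\,\delta^{ij}\delta_{l,-l'}\,,\qquad i,j=1,\dots,N\,,\qquad l,l'\neq0\,.
\ee
All norms refer to the positive Hermitian form with $(J^i_l)^\dagger=J^i_{-l}$, which depends on no parameter. We write $D$ for the level operator and $O_{kk'}$ for the block of an operator $O$ that maps level $k'$ to level $k$. The dimension of level $k$ is $e^{O(\sqrt k)}$.

The modes $B_l=\sum_iJ^i_l$ generate one factor of an orthogonal decomposition $\FF=\FF_B\otimes\cH$. The other factor is generated by the vectors $J_l$, the projections of $(J^1_l,\dots,J^N_l)$ orthogonal to $(1,\dots,1)$. For $a\in\CC^N$ with $\sum_ia_i=0$, the Miura construction makes $\cH$ a $\cW_N$ module with Toda momentum $(b+1/b)\rho+ia$, where $\rho_j=\frac{N+1}2-j$. The Virasoro generators are
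\be\label{vir}
L_l=\tfrac12\sum_{j\neq0,l}J_{l-j}\cdot J_j+(a-l\ep\rho)\cdot J_l\quad(l\ne0)\,,\qquad
L_0=D+\tfrac12(a^2-\ep^2\rho^2)\,,
\ee
with $c=N-1-12\ep^2\rho^2$. The dot product is bilinear.

Let $V$ be the semi-degenerate vertex operator at $z=1$, from momentum $a'$ to momentum $a$, normalised by $\lb0|V|0\rb=1$. Its charge is $\varkappa\omega_1$ or $\varkappa\omega_{N-1}$, depending on conventions, and we put $\varkappa=-iNm$. It obeys
\be\label{prim}
[L_l,V]=[L_0,V]+l\De V\,,\qquad \De=\tfrac12N(N-1)\,m(m-\ep)\,.
\ee
Here each $L_l$ carries the momentum of the module on which it acts. Given $n$ such operators $V_p$, with parameters $(a,a',m)=(a^{p-1},a^p,m_p)$, the blocks on the torus and on the sphere are
\be\label{blocks}
\cF=\Tr_\cH\big(V_1q_1^D\cdots V_nq_n^D\big)\,,\qquad
\cF=\lb0|V_1q_1^DV_2\cdots q_{n-1}^DV_n|0\rb\,.
\ee
On the torus $n\ge1$ and $a^0=a^n$. On the sphere $n\ge2$, and $a^0$, $a^n$ label the two full punctures.

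\subsection{The linear and necklace quiver theories}

To two partitions $\la,\mu$ one associates the $|\la|+|\mu|$ weights
\be\label{wts}
w=\begin{cases}\phantom{-}(\la'_s-r+1)\ep_1-(\mu_r-s)\ep_2\,,&(r,s)\in\la\,,\\
-(\mu'_s-r)\ep_1+(\la_r-s+1)\ep_2\,,&(r,s)\in\mu\,,\end{cases}
\ee
where a prime denotes the transposed partition. Exchanging $\la$ and $\mu$ replaces each $w$ by $\ep-w$. For $N$-tuples of partitions the bifundamental factor is
\be
z(a,\vec\la;a',\vec\mu;m)=\prod_{i,j}\sN_{\la_i\mu_j}(a_i-a'_j-m)\,,\qquad \sN_{\la\mu}(x)=\prod_w(x+w)\,.
\ee
The tuples label the fixed points in the moduli spaces $M_k$ of framed rank $N$ sheaves, and the tangent weights at $\vec\la$ are the factors of $z(a,\vec\la;a,\vec\la;0)$ \cite{NY}. On the classes of the fixed points define
\be\label{ext}
\cE\,[\vec\mu]=\sum_{\vec\la}\frac{z(a,\vec\la;a',\vec\mu;m)}{z(a,\vec\la;a,\vec\la;0)}\,[\vec\la]\,.
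\ee
This is the Ext operator. Its kernel on $M_k\times M_{k'}$ is the equivariant Euler class of a vector bundle of rank $N(k+k')$.

The instanton partition functions $Z$ of the necklace with $n$ nodes and of the linear quiver with $n-1$ nodes are obtained by putting $\cE_p$ in place of $V_p$ in (\ref{blocks}). In the linear quiver $a^0$ and $a^n$ are flavour masses. We always add up the diagrams of given instanton numbers first, so that $Z$ is a power series in the $q_p$ with rational coefficients.

\subsection{The relation as an identity of series}\label{known}

We use the all-order relation in the form of the following two results.

\medskip
(i) The stable envelope of Maulik and Okounkov identifies $\FF$ with the localised equivariant cohomology of $\coprod_kM_k$ (\cite{MO}, chapters 3, 4 and 12--14; see also \cite{Smi}). We take the chamber in which the weights $a_i-a_j$ with $i<j$ are attracting. Then $[\vec\la]$ is an eigenvector of the first Chern class of the tautological bundle, which acts as $H=H_0+\ep H'$ with
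\begin{align}
H_0&=\sum_i\Big[\tfrac12\sum_{l,l'>0}\big(J^i_{-l}J^i_{-l'}J^i_{l+l'}+J^i_{-l-l'}J^i_lJ^i_{l'}\big)
+\sum_{l>0}\big(a_i+\tfrac{l-1}2\ep\big)J^i_{-l}J^i_l\Big]\,,\nonumber\\
H'&=\sum_{i<j}\sum_{l>0}l\,J^i_{-l}J^j_l\,.\label{ham}
\end{align}
Its eigenvalue is $E_{\vec\la}=\sum_i\sum_{(r,s)\in\la_i}(a_i+(r-1)\ep_1+(s-1)\ep_2)$. The component of $[\vec\la]$ in which the $i$th boson has level $|\la_i|$ for every $i$ is
\be\label{lead}
\pm\prod_{i<j}\sN_{\la_i\la_j}(a_i-a_j)\;\,\mathsf j_{\la_1}\otimes\cdots\otimes\mathsf j_{\la_N}\,.
\ee
The $\mathsf j_\la$ are Jack polynomials \cite{Nak}. For real $\ep_1$ they are real and orthogonal, and $\|\mathsf j_\la\|^2=|\sN_{\la\la}(0)|$.

\medskip
(ii) Under this identification
\be\label{agt}
\cE=\exp\Big((\ep-m)\sum_{l>0}\frac{B_{-l}}l\Big)\exp\Big(m\sum_{l>0}\frac{B_l}l\Big)\otimes V\,.
\ee
Negu\c t \cite{Neg} proved for every $N$ that $\cE$ has this form with an operator $V$ obeying (\ref{prim}). That is all our proof uses. (His mass is our $\ep-m$.) That $V$ is the semi-degenerate $\cW_N$ vertex operator is the result of Fateev and Litvinov \cite{FL}.

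\medskip
Write $q_p=z_{p+1}/z_p$, with $z_{n+1}=qz_1$ on the torus. Contracting the $B_l$ gives
\be\label{rel}
Z=Z_{\U(1)}\,\cF\,.
\ee
With $e_{pp'}=Nm_p(\ep-m_{p'})$, the first factor is
\be\label{u1}
Z_{\U(1)}=\prod_{p<p'}\Big(1-\frac{z_{p'}}{z_p}\Big)^{-e_{pp'}}\;
\prod_{k\ge1}\bigg[\frac1{1-q^k}\prod_{p,p'}\Big(1-q^k\frac{z_{p'}}{z_p}\Big)^{-e_{pp'}}\bigg],
\ee
where $q=0$ on the sphere.

\section{Toda blocks \& $\SU(N)$ quivers at any coupling}\label{any}

We first state the result. We then bound the vertex operator, construct the reparameterisations of the circle for complex parameters, and combine the two.

\subsection{The relation as an identity of functions}

Put $z_p=e^{iu_p}$ and $q=e^{2\pi i\tau}$. On the torus let $\cC$ be the set of $(\tau,u_1,\dots,u_n)$ with $\Im\tau>0$ and the $u_p$ distinct modulo $2\pi(\ZZ+\tau\ZZ)$. On the sphere there is no $\tau$, and the $u_p$ are distinct modulo $2\pi\ZZ$. The universal cover of $\cC$, modulo a common translation of the $u_p$, is the Teichm\"uller space $\cT$ of the torus with $n$ punctures or of the sphere with $n+2$ punctures. The weak coupling region, where all $|q_p|<1$, is convex in $\cC$. We fix a lift of it to $\cT$.

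Call $a$ {\em non-degenerate} if
\be\label{nd}
\inf_{r,s\ge1}|a_i-a_j-\omega_{rs}|>0\quad\text{for all }i\neq j\,,\qquad \omega_{rs}=r\ep_1+s\ep_2\,.
\ee
For $\Im\ep_1>0$, and also for rational $b^2<0$, this only says that the Kac determinant does not vanish. For irrational $b^2<0$ it says that no $a_i-a_j$ is real. For $\Im\ep_1>0$ we also need the inverse double gamma function in the form
\be
G(x)=\prod_{r,s\ge1}\Big(1-\frac x{\omega_{rs}}\Big)\exp\Big(\frac x{\omega_{rs}}+\frac{x^2}{2\omega_{rs}^2}\Big).
\ee

\paragraph{Theorem.}{\em Let $b\ne0$ and the masses be arbitrary complex numbers, and let $a^p$ be non-degenerate at each gauge node. Then $Z$ and $\cF$ converge absolutely for $|q_p|<1$ and extend to holomorphic functions on all of $\cT$, where they satisfy (\ref{rel}). Moreover
\be\label{entire}
Z\prod_{\text{gauge nodes }p}\ \prod_{i\ne j}G(a^p_i-a^p_j)
\ee
is jointly holomorphic in the point of $\cT$, in $b$ with $\Re b>0$, and in all masses and Coulomb parameters, degenerate or not.}

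\medskip
As an example take $\SU(N)$ with $2N$ fundamentals, which is the sphere with $n=2$. The theorem says that $Z(q_1)$ has no singularity on any sheet other than $q_1=0,1,\infty$. Substitute $q_1=\theta_2^4(\mathfrak q)/\theta_3^4(\mathfrak q)$, so that $\cT$ is the half-plane $\Re\log\mathfrak q<0$. For small $\mathfrak q$ the function $Z$ is single valued and holomorphic in $\mathfrak q$. By the identity theorem it is single valued everywhere. Hence, for every $N$, its expansion in Zamolodchikov's elliptic nome \cite{Zam} converges in the whole disc $|\mathfrak q|<1$.

\subsection{The size of the vertex operator}

For given levels $k,k'$ we put
\be
K=k+k'+3\,,\qquad Y=K^{1/14}\,.
\ee
The letter $C$ denotes constants independent of $k$ and $k'$.

\paragraph{Proposition.}{\em If $a$ and $a'$ are non-degenerate, then
\be\label{bound}
\|V_{kk'}\|\le\|\cE_{kk'}\|\le\exp\big(CK^{14/15}\big)\,.
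\ee
For $k=0$ no condition on $a$ is needed, and for $k'=0$ none on $a'$. For $\Im\ep_1>0$ the constant is locally uniform in all parameters.}

\medskip
The first inequality holds because $V$ is the matrix element of $\cE$ in the vacuum of $\FF_B$. The second rests on two lemmas, proved in the appendix. Define
\be
P_k(a)=\prod_{i<j}\ \prod_{r,s\geq1,\ rs\le k}(a_i-a_j-\omega_{rs})\,.
\ee

\paragraph{Lemma 1.}{\em The matrix elements of $P_k(a)P_{k'}(-a')\,\cE_{kk'}$ in the oscillator basis are polynomials in $a,a',m,\ep_1,\ep_2$ of degree at most $\nu$, where $\nu\le CK\log K$.}

\medskip
The important point is that only half of the Kac zeros appear on each side. We can therefore avoid all poles, for all $\ep_1$ in the upper half-plane at once, by working in the region
\be\label{reg}
\Im(a_i-a_{i+1})\le-Y^3\,,\qquad \Im(a'_i-a'_{i+1})\ge Y^3\,,\qquad |a|,|a'|,|m|\le C_0Y^4\,,
\ee
where $C_0$ is fixed. We begin with
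\be\label{real}
\ep_1\in\RR\,,\qquad 1/Y\le|\ep_1|\le Y\,.
\ee
Let $e_{\vec\la}$ be the orthonormal basis of $\FF$ obtained by normalising the products of Jack polynomials. Let $v_{\vec\la}$ be the multiple of $[\vec\la]$ for which the component (\ref{lead}) equals $e_{\vec\la}$. Write $\cM$ for the matrix of $\cE_{kk'}$ in the bases $v_{\vec\la}(a)$ and $v_{\vec\mu}(a')$.

\paragraph{Lemma 2.}{\em Under (\ref{reg}) and (\ref{real}), $|\cM_{\vec\la\vec\mu}|\le\exp(CK/Y)$, where $C$ depends only on $N$ and $C_0$.}

\medskip
We prove the proposition in three steps. By Lemma 1 we may assume that $K$ is large.

\paragraph{Real $\ep_1$.}
Assume (\ref{reg}) and (\ref{real}). We have $\cE_{kk'}=S(a)\,\cM\,S(a')^{-1}$, where $Se_{\vec\la}=v_{\vec\la}$. So we must bound $S$ and $S^{-1}$.

The term $J^i_{-l}J^j_l$ of $H'$ changes the vector of levels $(k_1,\dots,k_N)$ by $l$ times a positive root of height $j-i$. Decompose $H'=\sum_{h\ge1}H'_h$ according to the total height $h=l(j-i)$. Since $J^i_{-l}J^i_l\le D$, on level $k$ we have $\|H'_h\|\le N^2hk$.

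The operator $H_0$ is diagonal in the basis $e_{\vec\la}$, and the imaginary part of its eigenvalue is $\sum_ik_i\Im a_i$. Suppose that the level vector differs from that of $\vec\la$ by a sum of $d$ simple roots. By (\ref{reg}), $E_{\vec\la}-H_0$ then has an inverse of norm at most $1/(Y^3d)$. The eigenvalue equation is solved by
\be\label{rec}
v_{\vec\la}=\sum_{d=0}^{Nk}v_d\,,\qquad v_0=e_{\vec\la}\,,\qquad
v_d=\ep\,(E_{\vec\la}-H_0)^{-1}\sum_{h=1}^dH'_h\,v_{d-h}\,.
\ee
For generic $a$ this is the only eigenvector with this eigenvalue and leading component, because $H$ is block triangular and no other diagonal block has the eigenvalue $E_{\vec\la}$. By continuity (\ref{rec}) holds throughout (\ref{reg}).

As $|\ep|\le Y$, we obtain
\be
d\,\|v_d\|\le\Lambda\sum_{h=1}^dh\,\|v_{d-h}\|\,,\qquad \Lambda=N^2K/Y^2\,.
\ee
The Taylor coefficients of $\exp(\Lambda x/(1-x))$ obey this recursion with equality, so they majorise the $\|v_d\|$. Taking $x=Y/(Y+1)$ gives
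\be
\|v_{\vec\la}\|\le(1+1/Y)^{Nk}e^{\Lambda Y}\le\exp(CK/Y)\,.
\ee
The rows of $S^{-1}$ are the left eigenvectors of $H$. They obey (\ref{rec}) with $H'$ transposed, and hence the same bound. The argument applies equally to $a$ and $a'$, since it only uses that the $\Im(a_i-a_{i+1})$ have a common sign and modulus at least $Y^3$. All matrices have size $e^{O(\sqrt K)}$, so Lemma 2 yields
\be\label{step1}
\|\cE_{kk'}\|\le\exp(CK/Y)\,.
\ee

\paragraph{Complex $\ep_1$.}
Keep $a,a',m$ fixed in (\ref{reg}). Let $f(\ep_1)$ be the matrix element of $\cE_{kk'}$ between two fixed unit vectors. For $\Im\ep_1\ge0$ we have $\Im\omega_{rs}\ge0$, so every factor of $P=P_k(a)P_{k'}(-a')$ has modulus at least one. By Lemma 1, $f$ is therefore a rational function without poles in the upper half-plane. For such a function
\be\label{poisson}
\log|f(\ep_1)|\le\frac1\pi\int_\RR\frac{\Im\ep_1}{|x-\ep_1|^2}\,\log|f(x)|\,\D x\,.
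\ee
For $1/Y\le|x|\le Y$ we use (\ref{step1}). For the other $x$ a crude bound is enough. The function $x^\nu Pf$ is a polynomial of degree at most $2\nu$. On $[1,2]$ it is bounded by $\exp(CK\log^2K)$, by (\ref{step1}) and because each factor of $P$ is $O(K)$ there. By Chebyshev's inequality it exceeds this bound at any other $x$ by at most the factor $(C+C|x|)^{2\nu}$. Since $|P|\ge1$,
\be
\log|f(x)|\le CK\log K\,\big(\log K+\big|\log|x|\big|\big)\,,\qquad x\in\RR\setminus\{0\}\,.
\ee
The kernel in (\ref{poisson}) is at most $C/(1+x^2)$, locally uniformly in $\ep_1$. The ranges $|x|<1/Y$ and $|x|>Y$ thus contribute at most $CK\log^2K/Y$. We conclude that in the region (\ref{reg})
\be\label{step2}
\|\cE_{kk'}\|\le\exp\big(CK\log^2K/Y\big)\,.
\ee
For fixed real $\ep_1\neq0$ and large $K$ the same bound is contained in (\ref{step1}).

\paragraph{Arbitrary Coulomb parameters.}
Now let $a,a',m$ be as in the proposition, and put
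\be
a(t)=a-it\rho\,,\qquad a'(t)=a'+it\rho\,.
\ee
For large $K$ these satisfy (\ref{reg}) on the disc $|t-2Y^3-Y^4|\le Y^4$. Let $f(t)$ and $P(t)$ be as above, evaluated on this line. Then $g(t)=f(t)P(t)/P(0)$ is a polynomial of degree at most $\nu$.

If $x$ has positive distance from the set of the $\omega_{rs}$, then
\be
\sum_{rs\le K}\frac1{|x-\omega_{rs}|}\le C\sqrt K\log K\,.
\ee
Indeed, one of $r,s$ is at most $\sqrt K$. When that one is fixed, the $\omega_{rs}$ form an arithmetic progression with at most $K$ terms. It follows that $|P(t)/P(0)|\le\exp(CY^4\sqrt K\log K)$ on the disc, so $g$ obeys a bound of the form (\ref{step2}) there. The maximum principle outside the disc, applied to $g(t)/(t-2Y^3-Y^4)^\nu$, gives
\be
|f(0)|=|g(0)|\le(1+2/Y)^\nu\max_{\rm disc}|g|\le\exp\big(CK^{13/14}\log^2K\big)\,.
\ee
This implies (\ref{bound}). Non-degeneracy entered only through $P(0)$, and $P_0=1$. For $\Im\ep_1>0$ all constants were locally uniform. The proposition is proved.

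The convergence of (\ref{blocks}) and of $Z$ for $|q_p|<1$ follows at once.

\subsection{Reparameterisations for complex parameters}

For smooth $2\pi$-periodic functions $f=\sum_lf_le^{ilx}$ and $\zeta=\sum_l\zeta_le^{ilx}$, the latter vector valued, put
\be
T(f)=\sum_lf_l\Big(L_l-\frac c{24}\delta_{l,0}\Big)\,,\qquad J(\zeta)=\sum_{l\ne0}\zeta_l\cdot J_l\,.
\ee
We write $\sL=T(1)=D+\ell$, where $\ell=\frac12a^2-\frac{N-1}{24}$. If $T^0$ denotes $T$ at $a=\ep=0$, then (\ref{vir}) reads
\be\label{split}
T(f)=T^0(f)+J(af+i\ep\rho f')+\tfrac12a^2f_0\,.
\ee

Suppose first that $a$ and $i\ep$ are real, so that $\cH$ is a unitary positive energy representation. We use the following standard facts \cite{GW,TL,FH}. The operator $T(f)(D+1)^{-1}$ is bounded, continuously in $f\in C^\infty$. Let $\vphi$ be a diffeomorphism of $\RR$ with $\vphi(x+2\pi)=\vphi(x)+2\pi$. Solving $\dot U=iT(\dot\vphi_t\circ\vphi_t^{-1})U$ along $\vphi_t=(1-t)\,{\rm id}+t\vphi$ defines a unitary operator $U(\vphi)$. On smooth vectors, and for any smooth family of $\vphi$,
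\be\label{U}
\dot U=\big(iT(\dot\vphi\circ\vphi^{-1})+c\,s_1\big)U\,,\qquad
T(\vphi_*f)\,U=U\big(T(f)+c\,s_2\big)\,.
\ee
Here $\vphi_*f=(\vphi'f)\circ\vphi^{-1}$. The numbers $s_1,s_2$ come from the Virasoro cocycle. They depend on $\vphi,\dot\vphi,f$ but not on the representation.

Now treat the last two terms of (\ref{split}) in the interaction picture. Since $(U^0)^{-1}J(\zeta)U^0=J(\zeta\circ\vphi)$, and two currents commute up to a number,
\be\label{Uexp}
U(\vphi)=e^\sigma\,U^0(\vphi)\,e^{iJ(\zeta)}=e^\sigma\,e^{iJ(\zeta\circ\vphi^{-1})}\,U^0(\vphi)\,.
\ee
The function $\zeta$ is smooth in $x$ and linear in $(a,\ep)$, and $\sigma$ is a quadratic polynomial in $(a,\ep)$.

We take (\ref{Uexp}) as the definition for complex $a$ and $\ep$. Let $\|\zeta\|^2=\sum_l|l||\zeta_l|^2$. A unit vector $\psi$ of level $k$ contains at most $k$ quanta, so
\be
\|e^{iJ(\zeta)}\psi\|\le\sum_{j\ge0}\frac{(2\|\zeta\|)^j(k+j)^{j/2}}{j!}\le C\,e^{4\|\zeta\|\sqrt k}\,,
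\ee
with $C$ bounded for bounded $\|\zeta\|$. Hence for every $\delta>0$ the operators $Ue^{-\delta D}$ and $e^{-\delta D}U$ are bounded and entire in $(a,\ep)$. Place the identities (\ref{U}), the first in integrated form, between two factors $e^{-\delta D}$. Both sides are then entire, and they agree for real $a$ and $i\ep$. So in this sense (\ref{U}) holds for all $a$ and $\ep$.

Call an operator $X$ {\em damped} if $\|X_{kk'}\|\le Ce^{-\delta(k+k')}$ for some $\delta>0$. It is then a trace class operator between two factors $e^{-\delta D/2}$. Alternating products of damped operators and $U$'s therefore have well-defined traces, which may be differentiated using (\ref{U}).

\subsection{The continuation}

\paragraph{Frames.}
We start with the torus. A {\em frame} over $(\tau,u)\in\cC$ consists of disjoint smooth simple closed curves $\Gamma_0,\dots,\Gamma_n=\Gamma_0+2\pi\tau$ on the cylinder $\CC/2\pi\ZZ$. Each winds once, they are ordered from bottom to top, and $u_p$ lies in the annulus between $\Gamma_{p-1}$ and $\Gamma_p$. This annulus is uniformised by a unique conformal map $g_p$ of a strip $-h^-_p\le\Im x\le h^+_p$, with $h_p^\pm>0$ and
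\be
g_p(x+2\pi)=g_p(x)+2\pi\,,\qquad g_p(0)=u_p\,.
\ee
By elliptic regularity for the Dirichlet problem, $g_p$ is smooth up to the boundary and depends smoothly on the frame. Put $g_{n+1}=g_1+2\pi\tau$ and $h^-_{n+1}=h^-_1$. Neighbouring annuli are glued by diffeomorphisms $\vphi_p$, defined by
\be\label{glue}
g_p\big(\vphi_p(x)+ih_p^+\big)=g_{p+1}\big(x-ih^-_{p+1}\big)\,,\qquad x\in\RR\,.
\ee
To the frame we assign the amplitude
\be\label{amp}
\cA=\Tr\big(X_1U_1\cdots X_nU_n\big)\,,\qquad X_p=e^{-h_p^-\sL}\,V_p\,e^{-h_p^+\sL}\,,\qquad U_p=U(\vphi_p)\,,
\ee
where $U_p$ carries the momentum $a^p$. By (\ref{bound}), $X_p$ is damped however small the $h_p^\pm$ are. This is why a subexponential bound is needed: far from weak coupling the annuli are thin.

Let $\cA_0$ be the same amplitude, with the same $\ep$, but with all $V_p=1$ and all $a^p=0$. If the curves are horizontal, then $g_p(x)=u_p+x$ and $U_p=\exp(i\Re(u_{p+1}-u_p)\sL)$, where $u_{n+1}=u_1+2\pi\tau$. In that case
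\be\label{hor}
\cA=\cF\,\prod_pq_p^{\ell_p}\,,\qquad \cA_0=\eta(\tau)^{1-N}\,,
\ee
where $\ell_p$ is the value of $\ell$ for $a^p$ and $\eta$ is the Dedekind function.

\paragraph{Varying the frame.}
Let $v$ be periodic and holomorphic on the $p$th strip, with smooth boundary values $v^\pm(x)=v(x\pm ih_p^\pm)$. Applying (\ref{prim}) to each Fourier mode gives
\be\label{ward}
T(v^-)X_p-X_pT(v^+)=v(0)\,[\sL,X_p]-i\De_p\,v'(0)\,X_p\,.
\ee
The blocks of the first term decay exponentially in $k'$, those of the second in $k$, and the right-hand side is damped. Hence both terms on the left are damped.

For a smooth family of frames put $v_p=\dot g_p/g_p'$. Differentiating (\ref{glue}) we find
\be
\dot\vphi_p\circ\vphi_p^{-1}=(\vphi_p)_*\big(v^-_{p+1}-i\dot h^-_{p+1}\big)-v_p^+-i\dot h_p^+\,.
\ee
By (\ref{U}), up to a multiple of $U_p$ with a coefficient independent of $a^p$,
\be
\dot U_p=iU_pT(v^-_{p+1})-iT(v^+_p)U_p+\dot h^-_{p+1}U_p\sL+\dot h^+_p\sL U_p\,.
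\ee
In $\dot\cA$ the last two terms cancel against the derivatives of the $X_p$. The first two combine into the left-hand side of (\ref{ward}), except for the mismatch $v_{n+1}-v_1=2\pi\dot\tau/g_1'$. Therefore
\be\label{var}
\dot\cA=\vartheta\,\cA+\sum_p\big(iv_p(0)\,\cA^{(p)}+\De_p\,v_p'(0)\,\cA\big)+2\pi i\,\dot\tau\,\cA^{(*)}\,.
\ee
In $\cA^{(p)}$ the factor $X_p$ is replaced by $[\sL,X_p]$. In $\cA^{(*)}$ the factor $X_1$ is replaced by $T((1/g_1')^-)X_1$. The anomaly $\vartheta$ depends only on $c$ and on the family of frames, so it is the same for $\cA$ and $\cA_0$.

For $\cA_0$ the sum over $p$ in (\ref{var}) is absent. In particular $\dot\cA_0=\vartheta\cA_0$ when $\tau$ is constant. By (\ref{hor}), $\cA_0\neq0$ for every frame that can be deformed at constant $\tau$ into a horizontal one, with the $u_p$ allowed to move. For such frames define
\be\label{Phi}
\Phi=\eta(\tau)^{1-N}\,\frac{\cA}{\cA_0}\,\prod_pg_p'(0)^{-\De_p}\,,
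\ee
with the powers chosen continuously along the family. We have
\be
v_p(0)=\frac{\dot u_p}{g_p'(0)}\,,\qquad
v_p'(0)=\frac{\D}{\D t}\log g_p'(0)-\dot u_p\,\frac{g_p''(0)}{g_p'(0)^2}\,.
\ee
Thus both $\vartheta$ and the derivative of $\log g_p'(0)$ drop out of $\dot\Phi$, and
\be\label{lin}
\dot\Phi=\Phi_\tau\,\dot\tau+\sum_p\Phi_p\,\dot u_p\,.
\ee
The coefficients depend on the frame but not on the direction in which it is varied.

\paragraph{Continuation along a path.}
Let $\gamma(t)$, $0\le t\le1$, be a smooth path in $\cC$ that starts at weak coupling. Consider the points $\gamma(t)+y$, with $y$ in a small ball around $0\in\CC^{n+1}$. At $t=0$ choose horizontal frames depending smoothly on $y$. Transport them in $t$ with a vector field on $\CC$ that is the sum of two parts: a real-linear part, which fixes the period $2\pi$ and moves the period $2\pi\tau$, and doubly periodic bump functions, which give the $u_p$ their prescribed velocities. This produces frames over $\gamma(t)+y$ that are smooth in $(t,y)$.

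Each of them has $\cA_0\ne0$. To see this for the frame at $(t,y)$, take the frames at $(s,y)$, $0\le s\le t$, and apply to each the real-linear map that fixes $1$ and takes $\tau(s,y)$ to $\tau(t,y)$. The result is a deformation at constant $\tau$ starting from a horizontal frame.

So (\ref{Phi}) defines a continuously differentiable function $\Phi(t,y)$. Equation (\ref{lin}) says that
\be
\partial_{\bar y}\Phi=0\,,\qquad \partial_t\Phi=\dot\gamma\cdot\partial_y\Phi\,.
\ee
Hence $\Phi(t,y)=F_t(\gamma(t)+y)$, where $F_t$ is holomorphic near $\gamma(t)$ and locally independent of $t$. By (\ref{hor}), $F_0=\cF\prod_pq_p^{\ell_p}$, and the prefactor is entire and nowhere zero on $\cC$. We have thus continued $\cF$ along $\gamma$. By the monodromy theorem it extends to the universal cover of $\cC$. It is translation invariant at weak coupling, hence everywhere, and so it is a function on $\cT$.

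\paragraph{The sphere.}
Here a frame consists of $\Gamma_1,\dots,\Gamma_{n-1}$, and $h_1^-=h_n^+=\infty$. We take $\cA=X_1U_1\cdots U_{n-1}X_n$ with
\be
X_1=\lb0|V_1e^{-h_1^+\sL}\,,\qquad X_n=e^{-h_n^-\sL}V_n|0\rb\,.
\ee
By the proposition these vectors decay exponentially in the level for all $a^0$ and $a^n$. Let $\kappa_-$ be the limit of $g_1(x)-x$ as $\Im x\to-\infty$, and $\kappa_+$ that of $g_n(x)-x$ as $\Im x\to+\infty$. Then $v_1$ has only modes $l\le0$ and $v_n$ only modes $l\ge0$, with zero modes $\dot\kappa_-$ and $\dot\kappa_+$. Consequently
\be
\lb0|T(v_1)=\dot\kappa_-\ell_0\lb0|\,,\qquad T(v_n)|0\rb=\dot\kappa_+\ell_n|0\rb\,,
\ee
and the last term of (\ref{var}) is replaced by $i(\ell_n\dot\kappa_+-\ell_0\dot\kappa_-)\cA$. We remove it by multiplying $\cA$ by $\exp(i\ell_0\kappa_--i\ell_n\kappa_+)$, and treat $\cA_0$ in the same way. Then $\dot\cA_0=\vartheta\cA_0$, and for horizontal frames $\cA_0=1$ and $\cA=z_1^{\ell_0}z_n^{-\ell_n}\cF\prod_pq_p^{\ell_p}$. The rest of the argument is unchanged, with $\tau$ and $\eta$ omitted.

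\paragraph{End of the proof.}
None of the factors $1-q^kz_{p'}/z_p$ in (\ref{u1}) vanishes on $\cC$, so $Z_{\U(1)}$ extends to $\cT$. Then so does $Z$, and (\ref{rel}) persists.

Finally let $\Im\ep_1>0$. Multiply each $V$ by $\prod_{i<j}G(a_i-a_j)G(a'_j-a'_i)$, leaving out the factors that belong to flavour nodes. This multiplies $Z$ by the product in (\ref{entire}). By Lemma 1 the new matrix elements are holomorphic in all parameters. They obey (\ref{bound}) locally uniformly away from the hypersurfaces $a_i-a_j=\omega_{rs}$ and $a'_i-a'_j=\omega_{rs}$, which form a locally finite family. The maximum principle on small discs in the direction $(\rho,\rho)$ extends the bound across them. Thus $\cA$ is holomorphic in the parameters. So is $\cA_0$, which does not vanish. It follows that (\ref{entire}) is holomorphic, and the theorem is proved.

\section{Discussion and outlook}\label{disc}

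We have shown that the relation between chiral blocks and instanton partition functions proposed in \cite{W} holds for all values of the gauge couplings. Neither side is singular in the interior of Teichm\"uller space. For $b^2\notin(-\infty,0]$ the continuation creates no poles in the Coulomb parameters beyond the zeros of the Kac determinant. In particular, the image of $Z$ under any element of the mapping class group is a well-defined function.

Each side of the relation supplied one half of the proof. For $N>2$ the Ward identity (\ref{prim}) does not determine $V$, and the bound on $V$ came from the instanton moduli space. The continuation, on the other hand, used the Virasoro symmetry, which is not visible in the sum over diagrams.

Several questions are not settled here. Our bounds are only locally uniform in the Coulomb parameters, so they do not prove the convergence or the crossing symmetry of the integral of $|Z|^2$ considered in \cite{W}. They also do not describe the behaviour at the strongly coupled cusps. We have treated only simple and full punctures. For irrational $b^2<0$ we have excluded real $a_i-a_j$, where the poles are dense. Finally, there is no reason to think that the exponent $14/15$ is optimal.

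\appendix
\section{Appendix}

Here we prove the two lemmas used in section \ref{any}.

\subsection{Poles in the oscillator basis}

To prove Lemma 1 we keep $\ep_1,\ep_2$ independent and set $\ep_1\ep_2=-1$ at the end. Let $\pi$ be the proper map from $M_k$ to the affine ADHM quotient. Let $\mathcal Y$ be the closed set of points of this quotient that the framing torus attracts to the origin, in the chosen chamber.

The fixed locus of the framing torus in $M_k$ is a union of products of Hilbert schemes. Up to sign, an oscillator monomial is the class there created by the Nakajima operators of the point $0\in\CC^2$. This class is supported over the origin. We use two properties of stable envelopes (\cite{MO}, chapters 3 and 4; \cite{BFN}, chapter 5). First, the envelope of such a class comes from the non-localised equivariant Borel--Moore homology of $\pi^{-1}(\mathcal Y)$. Second, the inverse of the stable envelope is, up to signs, the transpose of the envelope for the opposite chamber.

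A matrix element of $\cE_{kk'}$ is therefore a numerical multiple of the equivariant integral of a non-localised class on $\pi^{-1}(\mathcal Y_{\rm opp})\times\pi^{-1}(\mathcal Y)\subset M_k\times M_{k'}$. This class is the product of two envelopes and of the Euler class of the Ext bundle.

In terms of the ADHM matrices $(\mathsf B_1,\mathsf B_2,\mathsf I,\mathsf J)$, the functions on the affine quotient are generated by the traces of words $\mathsf W$ in $\mathsf B_1,\mathsf B_2$ and by the entries of the matrices $\mathsf{JWI}$ \cite{LP}. On $\mathcal Y$ the traces vanish, and so do all entries outside one strict triangle. By the equation $[\mathsf B_1,\mathsf B_2]+\mathsf{IJ}=0$, reordering a word changes $\mathsf{JWI}$ by products of shorter such matrices. Hence finitely many strictly triangular entries of the matrices $\mathsf J\mathsf B_1^{r-1}\mathsf B_2^{s-1}\mathsf I$ give a closed equivariant embedding of $\mathcal Y$ in a vector space. The weights of this space are
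\be\label{Yw}
a'_i-a'_j+\omega_{rs}\,,\qquad i<j\,,\quad r,s\ge1\,,
\ee
and each occurs at most once. For $\mathcal Y_{\rm opp}$ they are $a_j-a_i+\omega_{rs}$. Pushing the class forward to the product of the two vector spaces shows that the integral is a polynomial divided by a product of distinct weights of these two kinds.

By localisation, a factor can only survive in the denominator if it is proportional to a tangent weight at a fixed point. A weight in (\ref{wts}) equals $\omega_{rs}$ with $r,s\ge1$ only if it is of the first type and $\la$ contains an $r\times s$ rectangle. A weight $-\omega_{rs}$ is accompanied by the weight $\omega_{r+1,s+1}$ of the exchanged pair. In both cases $rs$ is at most the instanton number. So the denominator divides $P_k(a)P_{k'}(-a')$, which has degree $O(K\log K)$.

Finally, the envelope of a level $k$ monomial with $j$ oscillators has degree $Nk+j$, the Euler class has degree $N(k+k')$, and $\dim M_k=2Nk$. The integral is thus homogeneous of degree $j+j'\le k+k'$. This proves Lemma 1.

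As a check of the conventions take $N=2$, $k=0$ and $k'=1$. Put $f_i=(a'_i+m)^2-a_1^2$ and $x=a'_1-a'_2$. Equations (\ref{ext})--(\ref{lead}) give
\be
\lb0|\cE J^1_{-1}|0\rb=\frac{f_1}{x+\ep}\,,\qquad
\lb0|\cE J^2_{-1}|0\rb=\frac1x\Big(\frac{\ep f_1}{x+\ep}-f_2\Big).
\ee
The only pole is at $x=-\ep$, as in (\ref{Yw}). The sum of the two is $2m$, as required by (\ref{agt}).

\subsection{Nekrasov factors for real $\ep_1$}

We now prove Lemma 2. By (\ref{ext}) and (\ref{lead}),
\be\label{M}
|\cM_{\vec\la\vec\mu}|=\frac{\prod_{i,j}|\sN_{\la_i\mu_j}(a_i-a'_j-m)|\;\prod_i|\sN_{\la_i\la_i}(0)\,\sN_{\mu_i\mu_i}(0)|^{-1/2}}
{\prod_{i>j}|\sN_{\la_i\la_j}(a_i-a_j)|\;\prod_{i<j}|\sN_{\mu_i\mu_j}(a'_i-a'_j)|}\,.
\ee

The first step is to move all arguments to one common value. The counting argument is that of \cite{LF2}, with the dependence on $\ep_1$ made explicit. Since $\ep_1$ and $\ep_2$ have opposite signs, each family in (\ref{wts}) is monotonic along rows and along columns, with steps of size at least $1/Y$. Every box lies in one of the first $\sqrt K$ rows or one of the first $\sqrt K$ columns. An interval of unit length therefore contains at most $8Y\sqrt K$ weights. There are at most $2K$ weights in all. So if $|x'+w|\ge1/Y$ for every $w$, then
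\be
\sum_w\frac1{|x'+w|}\le CY\sqrt K\,(Y+\log K)\le CY^2\sqrt K\,.
\ee
If in addition $|x-x'|\le CY^4$, the inequality $\log|1+z|\le|z|$ and the identity $Y^6\sqrt K=K/Y$ give
\be\label{shift}
\log|\sN_{\la\mu}(x)|\le\log|\sN_{\la\mu}(x')|+CK/Y\,.
\ee

Let $x_0=-\ep/2+i\xi$ with $\xi=Y\log K$, and put $I(\la,\mu)=\log|\sN_{\la\mu}(x_0)|$. This is symmetric in $\la,\mu$, because $|x_0+w|=|x_0+\ep-w|$. Apply (\ref{shift}) with $x'=x_0$ to the bifundamental factors of (\ref{M}), and with $x=x_0$ to the others. The latter is allowed by (\ref{reg}) for $i\neq j$. For $i=j$ it is allowed because the weights of $(\la,\la)$ have modulus at least $1/Y$. We obtain
\be
\log|\cM_{\vec\la\vec\mu}|\le\Sigma+CK/Y\,,\qquad
\Sigma=\sum_{i,j}\Big[I(\la_i,\mu_j)-\tfrac12I(\la_i,\la_j)-\tfrac12I(\mu_i,\mu_j)\Big].
\ee

The second step is to write $\Sigma$ as a quadratic form, as in the theory of limit shapes of Logan--Shepp and Vershik--Kerov (see \cite{NO}). For real $y$ put $t_1=e^{iy\ep_1}$, $t_2=e^{iy\ep_2}$ and $\chi_\la=\sum_{(r,s)\in\la}t_1^{r-1}t_2^{s-1}$. The weights (\ref{wts}) have the character \cite{NY}
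\be\label{char}
\sum_we^{iyw}=t_1t_2\,\chi_\la+\bar\chi_\mu-(1-t_1)(1-t_2)\,\chi_\la\bar\chi_\mu\,.
\ee
We insert this in
\be
\log|x_0+w|=\int_0^\infty\frac{\D y}y\Big(e^{-y}-e^{-\xi y}\cos\big(y(w-\ep/2)\big)\Big).
\ee
In $\Sigma$ the terms with $e^{-y}$ cancel, since the signed number of weights is zero. The terms linear in the $\chi$'s also cancel, since $\Re(e^{iy\ep/2}\chi)=\Re(e^{-iy\ep/2}\bar\chi)$. What remains is
\be
\Sigma=2\int_0^\infty\frac{\D y}y\,e^{-\xi y}\,\sin\frac{y\ep_1}2\,\sin\frac{y\ep_2}2\;
\Big|\sum_i\chi_{\la_i}-\sum_j\chi_{\mu_j}\Big|^2\,.
\ee
For $y\le2\pi/Y$ the two sines have opposite signs, so this range contributes a non-positive amount. The rest is at most
\be
2K^2\int_{2\pi/Y}^\infty\frac{\D y}y\,e^{-\xi y}\le\frac{K^{2-2\pi}}{\pi\log K}\le1\,.
\ee
Hence $\Sigma\le1$, which proves Lemma 2.

\end{document}
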